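\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\BB}{\bb B\otimes_{\min}\bb B}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{On the tensor square of $B(H)$ as a universal test object}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kavruk's non-commutative Namioka--Phelps theorem verifies nuclearity on a single test object. We show that the minimal tensor square of $B(\ell^2)$ is a test object of a much stronger kind: the identity map of every separable unital C*-algebra factors through it, exactly, by unital completely positive maps. In particular it verifies nuclearity. Together with the negative solution of Connes' embedding problem, this implies that no C*-completion of $B(\ell^2)\otimes B(\ell^2)$ is a quotient of an algebra with the weak expectation property. Thus QWEP is not preserved by minimal tensor products, and WEP is not preserved by maximal tensor products.
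\end{abstract}

\maketitle

Nuclearity is a condition on all tensor products, yet it can be checked on one. For Kadison spaces the test object is the square of Namioka and Phelps \cite{NP}. For C*-algebras, Kavruk \cite{Kavruk} proved that one may take the operator system
$$
\cl W_{3,2}=\{a\in\ell^\infty_6:\ a_1+a_2=a_3+a_4=a_5+a_6\},
$$
or its universal C*-algebra. Two weaker properties have test objects due to Kirchberg \cite{Kirchberg}. The full group algebra $C^*(\bb F_\infty)$ verifies the weak expectation property (WEP), and $\bb B=B(\ell^2)$ verifies the local lifting property. By an example of Pisier \cite{PisierEx}, these two together do not verify nuclearity. In this paper we show that a second copy of $\bb B$ changes the picture completely.

\vspace{0.2cm}

A unital C*-algebra $\cl A$ is called a \textit{retract} of $\cl B$ if there are unital completely positive (ucp) maps $\phi:\cl A\to\cl B$ and $\psi:\cl B\to\cl A$ with $\psi\circ\phi=\id$. Retracts of $\bb B$ are injective, so the separable ones are finite dimensional. In the setting of Namioka and Phelps, the tensor product of two injective objects is nuclear, and so are all of its retracts. Ozawa \cite{OzawaExp} discovered that this breaks down for C*-algebras: $\BB$ does not have WEP. His theorem is the closest predecessor of our main result.

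\begin{theorem}\label{thm-main}
Every separable unital C*-algebra $\cl A$ is a retract of $\BB$. If $\cl A$ is residually finite dimensional, then it is $*$-isomorphic to a C*-subalgebra of $\BB$, possibly with a different unit, which is the range of a conditional expectation.
\end{theorem}

The factorization is exact, and the second map takes its values in $\cl A$ itself, not merely in $\cl A^{**}$. So a property which passes to retracts can hold for $\BB$ only if it holds for all separable unital C*-algebras. Ozawa's theorem is one instance. For test objects we obtain:

\begin{theorem}\label{thm-test}
\begin{enumerate}
\item Every separable operator system $\cl S$ has a unital complete order embedding in $\BB$ with the following property. Each ucp map from $\cl S$ into a unital C*-algebra $\cl B$ extends to a ucp map from $\BB$ into $\cl B$.
\item A unital C*-algebra $\cl A$ is nuclear if and only if
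$$
\cl A\otimes_{\min}(\BB)=\cl A\otimes_{\max}(\BB).
$$
\end{enumerate}
\end{theorem}

A C*-algebra is \textit{QWEP} if it is a quotient of one with WEP. This class is closed under tensoring with nuclear algebras and under von Neumann algebra tensor products; see \cite{OzawaQWEP} and \cite{PisierBook} for the theory. To our knowledge it has remained open whether it is closed under minimal tensor products, and in particular whether $\BB$ is QWEP. We combine Theorem \ref{thm-main} with the negative solution of Connes' embedding problem \cite{MIP}, which is used nowhere else in the paper.

\begin{theorem}\label{thm-QWEP}
\begin{enumerate}
\item No C*-completion of the algebraic tensor product $\bb B\otimes\bb B$ is QWEP. In particular $\bb B\otimes_{\max}\bb B$ does not have WEP.
\item There is a separable unital C*-algebra $\cl A$ with WEP such that $\cl A\otimes_{\min}\cl A$ is not QWEP.
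\item For non-zero von Neumann algebras $\cl M$ and $\cl N$, the algebra $\cl M\otimes_{\min}\cl N$ is QWEP if and only if both are QWEP and one of them is nuclear as a C*-algebra.
\end{enumerate}
\end{theorem}

\noindent The parallel question for the local lifting property and the maximal tensor product was recently answered, also negatively, by Ioana \cite{Ioana} and Roydor \cite{Roydor}.

\vspace{0.2cm}

To prove Theorem \ref{thm-main} we place matrix models of $\cl A$ on subspaces of $\ell^2\otimes\ell^2$. Two opposite demands must be met. The elements of $\cl A$ must be norm limits of sums of elementary tensors, while no elementary tensor may induce an operator outside $\cl A$. We pass from $\cl A$ to a uniform Roe algebra, then to an algebra of monomial matrices with operator coefficients, and finally to $\BB$. The main estimate is Lemma \ref{lem-decay}.

Several devices are borrowed. The use of property (T) in $\BB$ goes back to \cite{Voiculescu}, \cite{JP} and \cite{OzawaExp}; its counterpart in quantum information is the entanglement test of \cite{AHL}. The first step discretizes a group action as in \cite{Vigolo} and reduces degrees as in \cite{RVW}. The second combines $\bb Z_2$-homology covers, as in \cite{AGS}, with Wiesner's conjugate bases \cite{Wiesner}.

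The first section fixes notation. The second proves Theorems \ref{thm-main} and \ref{thm-test}, and the third treats QWEP. A lemma on the unitary group is proved in the appendix.

\section{Preliminaries}

Tensor products of C*-algebras carrying a subscript are completed. We write $\tr$ for the normalized trace on a matrix algebra, $\|b\|_2=\tr(b^*b)^{1/2}$, and $\|b\|_\infty=\|b\|$. The symbol $\bb E$ denotes the average over a finite set. For finite dimensional Hilbert spaces $H_k$, the algebra of bounded sequences is $\prod_kB(H_k)$. A sequence is \textit{null} if its norms tend to zero.

\subsection{Retracts} In the definition of a retract it suffices that $\phi$ and $\psi$ be completely positive contractions. Indeed, $1=\psi(\phi(1))\leq\psi(1)\leq1$, so $\psi$ is unital and annihilates $1-\phi(1)$. We may then replace $\phi$ by $\phi+f(\cdot)(1-\phi(1))$, where $f$ is a state.

\subsection{Encodings} An \textit{encoding} of a finite dimensional Hilbert space $H$ in a Hilbert space $K$ is an isometry $V:H\otimes L\to K$, where $L\neq0$ is finite dimensional. It determines a $*$-homomorphism and a ucp map,
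$$
\iota(x)=V(x\otimes1)V^*,\qquad E(T)=(\id\otimes\tr)(V^*TV),
$$
and $E\circ\iota=\id$. For a sequence of encodings we use the same letters for the coordinatewise maps between the products.

\subsection{Monomial matrices} A matrix is \textit{monomial} if each row and each column has at most one non-zero entry. Let $X$ be a finite set and $H$ a finite dimensional Hilbert space. For $T\in B(\ell^2(X)\otimes H)$ and $p\in\{2,\infty\}$ we set
$$
\|T\|_{(p)}=\inf\Big\{\sum_j\|b_j\|_p:\ T=\sum_j\mu_j\otimes b_j,\ \mu_j\mbox{ monomial contractions}\Big\}.
$$
By Birkhoff's theorem, a doubly stochastic matrix $N$ is a convex combination of permutation matrices, so $\|N\otimes b\|_{(\infty)}\leq\|b\|$.

For sequences $X=(X_k)$ and $H=(H_k)$, let $\cl D_p(X,H)$ be the norm closure of
$$
\Big\{T\in\prod_kB(\ell^2(X_k)\otimes H_k):\ \sup_k\|T_k\|_{(p)}<\infty\Big\}.
$$
The norm $\|\cdot\|_{(\infty)}$ is submultiplicative and $*$-invariant, so $\cl D_\infty(X,H)$ is a C*-algebra. We use $\cl D_2(X,H)$ only as a closed subspace.

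\subsection{Uniform Roe algebras} Let $Z=(Z_k)$ be a sequence of finite metric spaces with integer distances. It has \textit{bounded geometry} if for each $R$ the balls of radius $R$ have uniformly bounded cardinality. A matrix indexed by $Z_k$ has \textit{propagation} at most $R$ if its $(z',z)$ entry vanishes whenever $d(z,z')>R$.

We let $\cl R(Z)\subset\prod_kB(\ell^2(Z_k))$ be the closure of the set of bounded sequences with uniformly bounded propagation. This C*-algebra contains the null sequences. If $Z$ has bounded geometry, then by edge colouring $\cl R(Z)$ is the closed span of the bounded sequences of monomial matrices with uniformly bounded propagation.

\subsection{Some spectral gap results} For a permutation $\sigma$ of a finite set we write $C_\sigma f=f\circ\sigma$. We need two classical facts.

\begin{theorem}[Margulis, Gabber--Galil; see \cite{HLW}]\label{thm-exp}
There is $\kappa<1$ with the following property. For every perfect square $D$ there are permutations $\tau_1,\dots,\tau_8$ of $\{1,\dots,D\}$ such that $\frac18\sum_jC_{\tau_j}$ has norm at most $\kappa$ on the functions of mean zero.
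\end{theorem}

\begin{theorem}[Kazhdan; see \cite{BHV}]\label{thm-T}
The group $\Gamma=SL_3(\bb Z)$ has property {\rm (T)}. Hence, for every unitary representation $\pi$, the projection onto the invariant vectors belongs to $C^*(\pi(\Gamma))$.
\end{theorem}

\noindent The quotients $SL_3(\bb Z/p\bb Z)$ provide irreducible representations of $\Gamma$ of arbitrarily large finite dimension.

\section{Main Results}

We begin by replacing arbitrary unitary matrices with permutations. The following lemma is proved in the appendix. Here $L^2(S)$ is formed with the uniform probability measure.

\begin{lemma}\label{lem-unitary}
Let $m\geq2$ and $\delta>0$. There are a finite family $(g_s)_{s\in S}$ in $U(m)$ and an isometry $V:\bb C^m\otimes\bb C^m\to L^2(S)$ with the following properties.
\begin{enumerate}
\item $\|V-W\|\leq\delta$, where $W(\xi\otimes e_j)(s)=\sqrt m\,\langle g_s^*\xi,e_j\rangle$.
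\item For each $u\in U(m)$ there is a permutation $\sigma$ of $S$ such that $\|g_{\sigma s}-u^*g_s\|\leq\delta$ for all $s$, and $\|C_\sigma V-V(u\otimes1)\|\leq\delta$.
\item There are a perfect square $D$ and, for $t=1,\dots,D$, permutations $\theta_t$, unitaries $h_t$ and unimodular scalars $\zeta_t$ such that $\|g_{\theta_ts}-g_sh_t\|\leq\delta$ for all $s,t$, and
$$
\Big\|\Big(\frac2D\sum_t\zeta_tC_{\theta_t}\Big)^n-VV^*\Big\|\leq2^{-n}+\delta\qquad(1\leq n\leq1/\delta).
$$
\item For all $h\in U(m)$ and all functions $f$ on $S$ with $|f|\leq1$,
$$
\big\|\bb E_s\,f(s)\,g_s(h-\tr(h)1)g_s^*\big\|\leq2/\sqrt m+\delta.
$$
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop-one}
Let $\cl A_0\subset\prod_kM_{m_k}$ be a separable unital C*-subalgebra, where $2\leq m_k\to\infty$. Let $\widetilde{\cl A}_0$ be the closed span of the null sequences and the sequences $(c_ka_k)$ with $c\in\ell^\infty$ and $a\in\cl A_0$. There are a sequence $Z$ of bounded geometry and encodings of $\bb C^{m_k}$ in $\ell^2(Z_k)$ such that
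$$
\iota(\cl A_0)\subset\cl R(Z)\quad\mbox{and}\quad E(\cl R(Z))\subset\widetilde{\cl A}_0.
$$
\end{proposition}

\begin{proof}
Choose unitaries $u_1,u_2,\dots$ generating $\cl A_0$. For each $k$, apply Lemma \ref{lem-unitary} with $m=m_k$ and $\delta=1/k$. Let $\sigma_i$ be the permutation attached to the $k^{\rm th}$ coordinate of $u_i$, and take $\tau_1,\dots,\tau_8$ from Theorem \ref{thm-exp}. On $Z_k=S\times\{1,\dots,D\}$ consider the permutations
$$
\alpha_i(s,t)=(\sigma_is,t),\qquad\beta(s,t)=(\theta_ts,t),\qquad\gamma_j(s,t)=(s,\tau_jt).
$$
Give the letters $\alpha_i^{\pm1}$ cost $i$, and the letters $\beta^{\pm1},\gamma_j^{\pm1}$ cost $1$. Let $d(z,z')$ be the smaller of $k$ and the least total cost of a word taking $z$ to $z'$. The formal words of cost at most $R$ form a finite set independent of $k$, so $Z$ has bounded geometry. We identify $\ell^2(Z_k)$ with $L^2(Z_k)$ by scaling. Our encoding is $V$ followed by the inclusion of the functions which do not depend on $t$.

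Let $q$ be the sequence of projections onto these functions. It is the norm limit of the powers of $\frac18\sum_jC_{\gamma_j}$, so $q\in\cl R(Z)$. Let $\zeta$ denote multiplication by $(s,t)\mapsto\zeta_t$. On the range of $q$ the element $2q\zeta C_\beta q\in\cl R(Z)$ acts as $\frac2D\sum_t\zeta_tC_{\theta_t}$. By Lemma \ref{lem-unitary}(3), its powers converge to $\iota(1)$ modulo null sequences. Thus $\iota(1)\in\cl R(Z)$. By (2), $\iota(u_i)-C_{\alpha_i}\iota(1)$ is null. This proves the first inclusion.

For the second, take a bounded sequence of propagation at most $R$. For $k>R$ it is a sum of terms $fC_w$, one for each formal word $w$ of cost at most $R$, where $f$ is a bounded sequence of multiplication operators. So it is enough to consider one word $w$, with $|f|\leq1$. Write $w(s,t)=(s',t')$. The motion of the second coordinate never depends on the first. Therefore, by induction on the length of $w$,
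$$
\|g_{s'}-v_k^*\,g_s\,h_{w,t}\|\leq R/k.
$$
Here $v=(v_k)\in\cl A_0$ is a product of the $u_i^{\pm1}$ depending only on $w$, and $h_{w,t}\in U(m_k)$ \textit{does not depend on} $s$. The formula for $W$ in (1) gives, up to null sequences,
$$
E(fC_w)=\bb E_{s,t}\,f(s,t)\,g_sg_{s'}^*=\big(\bb E_{s,t}\,f(s,t)\,g_sh_{w,t}^*g_s^*\big)v_k.
$$
Now apply (4) for each $t$. Up to a null sequence the last expression equals $c_kv_k$, where $c_k=\bb E_{s,t}f(s,t)\tr(h_{w,t}^*)$. Hence $E(fC_w)\in\widetilde{\cl A}_0$.
\end{proof}

The second step encodes a metric space in such a way that monomial matrices can perform short moves but not long ones, whatever their operator coefficients.

\begin{proposition}\label{prop-two}
Let $Z$ have bounded geometry. There are finite sets $X_k$, finite dimensional Hilbert spaces $H_k$, and encodings of $\ell^2(Z_k)$ in $\ell^2(X_k)\otimes H_k$ such that
$$
\iota(\cl R(Z))\subset\cl D_\infty(X,H)\quad\mbox{and}\quad E(\cl D_2(X,H))\subset\cl R(Z).
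$$
\end{proposition}

We describe the construction for one finite metric space $Z$ with integer distances. Fix an integer $\Delta\geq\max(1,\operatorname{diam}Z)$ and put $J=2^\Delta$. Form a connected graph on $Z\times\{0,1,\dots,J\}$ whose edge set $\cl E$ consists of
\begin{itemize}
\item \textit{horizontal edges} $\{(z,j),(z',j)\}$, for $z\neq z'$ and $j\geq1$, of weight $d(z,z')$;
\item \textit{spokes} $s_{z,j}=\{(z,0),(z,j)\}$ \textit{over} $z$, for $j\geq1$, of weight $\ell(z)$.
\end{itemize}
To define $\ell(z)$, order $Z$ linearly. Let $B(z)$ be the total weight of all horizontal edges and all spokes over points preceding $z$, and set recursively
\begin{equation}\label{eq-ell}
\ell(z)=3B(z)+2|\cl E|+2\Delta.
\end{equation}
In particular $\ell(z)\geq\Delta$, and $\ell(z')\geq3\ell(z)$ when $z'$ comes after $z$.

We add sets of edges, and sets of vertices, modulo $2$. For $y\subset\cl E$, let $\wt(y)$ be its total weight and $\partial y$ its set of vertices of odd degree. Fix a vertex $o=(z_0,0)$, put $n=\wt(\cl E)$, and define
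$$
Y_z=\{y\subset\cl E:\ \partial y=o+(z,j)\mbox{ for some }j\geq1\},\qquad X_z=Y_z\times\{0,1\}^n.
$$
Each $Y_z$ is a union of $J$ cosets of $\ker\partial$. So the sets $X_z$ are disjoint and have the same cardinality. Let $X$ be their union, and write $\bar x=z$ for $x\in X_z$.

Let $H=(\bb C^2)^{\otimes n}$, with standard basis $(e_i)_{i\in\{0,1\}^n}$. We allot to each edge as many tensor factors as its weight. For $y\subset\cl E$, let $F_y$ act by $\frac1{\sqrt2}\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$ on the factors allotted to edges of $y$, and by the identity on the others. Then $F_yF_{y'}=F_{y+y'}$. For $x=(y,i)$ we put $\eta_x=F_ye_i$. We have
\begin{equation}\label{eq-overlap}
|\langle\eta_{y,i},\eta_{y',i'}\rangle|\in\{0,\,2^{-\wt(y+y')/2}\},
\end{equation}
and the value is non-zero exactly when $i$ and $i'$ agree outside the factors allotted to $y+y'$. For fixed $y,i,y'$, this happens for $2^{\wt(y+y')}$ values of $i'$. The encoding, with $L=\bb C$, is
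\begin{equation}\label{eq-V}
V\delta_z=|X_z|^{-1/2}\sum_{x\in X_z}\delta_x\otimes\eta_x.
\end{equation}

\begin{lemma}\label{lem-proj}
$\|VV^*\|_{(\infty)}\leq1$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset U(H)$ be the group generated by three kinds of operators:
\begin{itemize}
\item the matrices $\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$ and $\left[\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right]$, acting on a single factor;
\item the operators $F_c$ with $\partial c=0$;
\item the permutations of tensor factors induced by permuting the indices $j\in\{1,\dots,J\}$.
\end{itemize}
Conjugation by $F_y$ permutes the generators of the first kind. It follows that $\Lambda$ permutes the vectors $\pm\eta_x$, $x\in X_z$, for each $z$. In particular $\Lambda$ is finite. By \eqref{eq-overlap} the lines $\bb C\eta_x$ are distinct, so $\Lambda$ acts on $X$. It is transitive on each $X_z$: the third kind changes $j$, the second changes $y$ within its coset, and the first changes $i$.

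Define a representation $\mu$ of $\Lambda$ by monomial unitaries, setting $\mu(\gamma)\delta_x=\pm\delta_{x'}$ when $\gamma\eta_x=\pm\eta_{x'}$, with the same sign. Then $\mu(\gamma)\otimes\gamma$ permutes the vectors $\delta_x\otimes\eta_x$ and fixes each $V\delta_z$.

Conversely, suppose $\sum_x\delta_x\otimes\xi_x$ is fixed by all these operators. If $\gamma\eta_x=\pm\eta_x$, then $\gamma\xi_x=\pm\xi_x$ with the same sign. For $x=(y,i)$, apply this to the conjugates by $F_y$ of the $n$ diagonal generators of the first kind. Their joint eigenspaces are the lines $\bb C\eta_{y,i'}$, so $\xi_x\in\bb C\eta_x$. By transitivity the coefficient is constant on each $X_z$. Hence $VV^*=\bb E_{\gamma\in\Lambda}\,\mu(\gamma)\otimes\gamma$.
\end{proof}

\begin{lemma}\label{lem-decay}
Let $\beta$ be an injection from a subset of $X$ into $X$. Let $b\in B(H)$, $z\in Z$ and $R\geq1$. Denote by $X_z'$ the set of $x\in X_z$ such that $\beta x$ is defined and $d(\overline{\beta x},z)\geq R$. Then
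$$
\frac1{|X_z|}\sum_{x\in X_z'}|\langle b\eta_x,\eta_{\beta x}\rangle|\leq2^{1-R/4}\,\|b\|_2.
$$
\end{lemma}

\begin{proof}
We may assume $R\leq\Delta$, since otherwise $X_z'$ is empty. Write $\ell=\ell(z)$. The set $Y_z$ is partitioned into the $J$-element sets
$$
\{y_j=y_0+s_{z,j}:\ 1\leq j\leq J\},\qquad\partial y_0=o+(z,0).
$$
Fix one of them. Define operators $M_j$ on the orthonormal bases $(\eta_{y_j,i})_i$ by
$$
M_j\eta_{y_j,i}=c_{j,i}\,\eta_{\beta(y_j,i)}\ \mbox{ if }(y_j,i)\in X_z',\qquad M_j\eta_{y_j,i}=0\ \mbox{ otherwise}.
$$
The unimodular scalars $c_{j,i}$ are chosen so that
$$
\tr(M_j^*b)=2^{-n}\sum_{i:\,(y_j,i)\in X_z'}|\langle b\eta_{y_j,i},\eta_{\beta(y_j,i)}\rangle|.
$$
Clearly $\|M_j\|_2\leq1$. We claim that
\begin{equation}\label{eq-orth}
|\tr(M_j^*M_{j'})|\leq2^{-\Delta}+2^{-R/2}\qquad(j\neq j').
\end{equation}
Granting this, $\|\frac1J\sum_jM_j\|_2^2\leq J^{-1}+2^{-\Delta}+2^{-R/2}\leq3\cdot2^{-R/2}$. The lemma then follows from the Cauchy--Schwarz inequality and an average over $y_0$.

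The left side of \eqref{eq-orth} is at most
$$
2^{-n}\sum_{i,i'}|\langle\eta_{y_j,i},\eta_{y_{j'},i'}\rangle|\;|\langle\eta_{\beta(y_j,i)},\eta_{\beta(y_{j'},i')}\rangle|,
$$
where both points are required to lie in $X_z'$. We fix $i$ and estimate the sum over $i'$. Since $\wt(y_j+y_{j'})=2\ell$, the first factor is at most $2^{-\ell}$ and is non-zero for at most $2^{2\ell}$ indices $i'$. Let $c=c(i')\subset\cl E$ be the sum of the first coordinates of $\beta(y_j,i)$ and $\beta(y_{j'},i')$. Then $\partial c=p+p'$, where the vertices $p$ and $p'$, possibly equal, lie over points at distance at least $R$ from $z$. Call $c$ \textit{light} if it contains at most one spoke over $z$ and no spoke over a later point.

A light set has weight at most $\ell+B(z)$, and there are at most $2^{|\cl E|}$ light sets. As $\beta$ is injective, \eqref{eq-overlap} shows that the second factors belonging to a given $c$ add up to at most $2^{\wt(c)/2}$. By \eqref{eq-ell}, the terms with $c$ light therefore contribute at most
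$$
2^{-\ell}\cdot2^{|\cl E|}\cdot2^{(\ell+B(z))/2}\leq2^{-\Delta}.
$$

Suppose now that $c$ is not light. We show that $\wt(c)\geq2\ell+R$. This is immediate if $c$ contains a spoke over a later point, or two spokes over $z$ and any third spoke. In the remaining case $c=s_{z,j_1}+s_{z,j_2}+c'$, where $j_1\neq j_2$ and $c'$ consists of horizontal edges. Then
$$
\partial c'=p+p'+(z,j_1)+(z,j_2).
$$
So $(z,j_1)$ has odd degree in $c'$, and a path in $c'$ joins it to another vertex of odd degree. The path stays in $Z\times\{j_1\}$, so it ends at $p$ or $p'$. By the triangle inequality its weight is at least $R$, as required.

Consequently the terms with $c$ not light contribute at most $2^{2\ell}\cdot2^{-\ell}\cdot2^{-\ell-R/2}=2^{-R/2}$. This proves \eqref{eq-orth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-two}]
We use the encoding \eqref{eq-V} for each $Z_k$. Let $t$ be a monomial contraction on $\ell^2(Z_k)$ of propagation at most $R$. We lift it to a monomial matrix $\tilde t$ on $\ell^2(X_k)$.

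Suppose $t\delta_z=c\,\delta_{z'}$ with $c\neq0$. Let $x=(y,i)\in X_z$, where $\partial y=o+(z,j)$. If $z'=z$, put $x'=x$. Otherwise put $x'=(y+e,i)$, where $e$ is the horizontal edge joining $(z,j)$ and $(z',j)$. Then $x\mapsto x'$ is a bijection of $X_z$ onto $X_{z'}$, and $\langle\eta_x,\eta_{x'}\rangle=\pm2^{-d(z,z')/2}$. Set
$$
\tilde t\,\delta_x=c\,\langle\eta_x,\eta_{x'}\rangle^{-1}\delta_{x'},
$$
and let $\tilde t$ vanish on $\ell^2(X_z)$ when $t\delta_z=0$. Then $\|\tilde t\|\leq2^{R/2}$ and $V^*(\tilde t\otimes1)V=t$. By Lemma \ref{lem-proj},
$$
\|\iota(t)\|_{(\infty)}=\|VV^*(\tilde t\otimes1)VV^*\|_{(\infty)}\leq2^{R/2}.
$$
The bound does not depend on $k$, so the first inclusion follows.

Next let $\mu$ be a monomial contraction on $\ell^2(X_k)$, with underlying partial injection $\beta$, and let $b\in B(H_k)$. The $(z',z)$ entry of $V^*(\mu\otimes b)V$ has modulus at most
$$
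\frac1{|X_z|}\sum_{x\in X_z,\ \beta x\in X_{z'}}|\langle b\eta_x,\eta_{\beta x}\rangle|.
$$
Keep only the entries with $d(z,z')\geq R$. Lemma \ref{lem-decay} bounds the absolute column sums of the resulting matrix by $2^{1-R/4}\|b\|_2$. Applied to $\beta^{-1}$ and $b^*$, it gives the same bound for the row sums. By the Schur test this also bounds the operator norm. By linearity, every $V^*TV$ is within $2^{1-R/4}\|T\|_{(2)}$ of a matrix of propagation less than $R$. Letting $R\to\infty$ gives the second inclusion.
\end{proof}

It remains to pass to $\BB$. We first show how to obtain control of row and column sums.

\begin{lemma}\label{lem-square}
Let $\Theta_k$ be finite sets and $H_k$ finite dimensional Hilbert spaces. There are isometries $U_k:\ell^2(\Theta_k)\otimes H_k\to\ell^2\otimes\ell^2$ with orthogonal ranges such that:
\begin{enumerate}
\item $\sum_kU_kT_kU_k^*\in\BB$ for every $T\in\cl D_\infty(\Theta,H)$;
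\item if $a,b\in\bb B$ are contractions, then the entries $T(\theta',\theta)\in B(H_k)$ of $T=U_k^*(a\otimes b)U_k$ satisfy
\begin{equation}\label{eq-rowcol}
\sup_\theta\sum_{\theta'}\|T(\theta',\theta)\|_2\leq1,\qquad\sup_{\theta'}\sum_\theta\|T(\theta',\theta)\|_2\leq1.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cl C_k$ be the convex hull of the operators $a\otimes b$, where $a$ and $b$ are contractions on $\ell^2(\Theta_k)$ and $\ell^2(\Theta_k)\otimes H_k$ respectively. It is a bounded set in a finite dimensional space. By random sampling, for all large $N_k$, every element of $\cl C_k$ is within $1/k$ of an unweighted average of $N_k$ such elementary tensors. Choose such numbers $N_1<N_2<\cdots$ among the dimensions of irreducible unitary representations $\pi_k$ of $\Gamma=SL_3(\bb Z)$. Put
$$
K_k=\ell^2(\Theta_k)\otimes\bb C^{N_k},\qquad K_k'=\ell^2(\Theta_k)\otimes H_k\otimes\bb C^{N_k}.
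$$
We identify the two copies of $\ell^2$ with $\bigoplus_kK_k$ and $\bigoplus_kK_k'$, and define
$$
U_k(\delta_\theta\otimes\xi)=N_k^{-1/2}\sum_{t=1}^{N_k}(\delta_\theta\otimes e_t)\otimes(\delta_\theta\otimes\xi\otimes e_t)\in K_k\otimes K_k'.
$$

(1) Let $\Gamma$ act on $K_k$ by $1\otimes\pi_k$ and on $K_k'$ by $1\otimes1\otimes\overline{\pi_k}$. Let $\Omega_k$ be the projection onto the line spanned by $\sum_te_t\otimes e_t$. By Schur's lemma, the projection $\Omega$ onto the invariant vectors in $\ell^2\otimes\ell^2$ equals $1\otimes\Omega_k$ on $K_k\otimes K_k'$ and vanishes on $K_k\otimes K_l'$ for $k\neq l$. By Theorem \ref{thm-T}, $\Omega\in\BB$.

We may assume $\|T_k\|_{(\infty)}<1$ for all $k$. Define $v\delta_\theta=\delta_\theta\otimes\delta_\theta$. Then $vv^*$ is the average of $\varepsilon\otimes\varepsilon$ over the diagonal sign matrices $\varepsilon$. If $\mu$ is a monomial contraction, and $\mu^0$ is obtained by replacing its non-zero entries by $1$, then $v\mu v^*=(\mu\otimes\mu^0)vv^*$. It follows that $T_k'=(v\otimes1)T_k(v\otimes1)^*$ belongs to $\cl C_k$. Approximate it within $1/k$ by $N_k^{-1}\sum_ta_{k,t}\otimes b_{k,t}$, and form the contractions
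$$
a=\bigoplus_k\sum_ta_{k,t}\otimes e_{tt},\qquad b=\bigoplus_k\sum_tb_{k,t}\otimes e_{tt}.
$$
Then
$$
\Omega(a\otimes b)\Omega=\bigoplus_k\Big(\frac1{N_k}\sum_ta_{k,t}\otimes b_{k,t}\Big)\otimes\Omega_k,\qquad\sum_kU_kT_kU_k^*=\bigoplus_kT_k'\otimes\Omega_k.
$$
The difference is compact, and $\BB$ contains the compact operators. This proves (1).

(2) Write $a(\theta't',\theta t)\in\bb C$ and $b(\theta't',\theta t)\in B(H_k)$ for the entries of the compressions of $a$ and $b$ to $K_k$ and $K_k'$. Then
$$
T(\theta',\theta)=\frac1{N_k}\sum_{t,t'}a(\theta't',\theta t)\,b(\theta't',\theta t).
$$
For fixed $\theta,t$ we have $\sum_{\theta',t'}|a(\theta't',\theta t)|^2\leq1$ and $\sum_{\theta',t'}\|b(\theta't',\theta t)\|_2^2\leq1$. The Cauchy--Schwarz inequality gives the first bound in \eqref{eq-rowcol}. The second follows by taking adjoints.
\end{proof}

Condition \eqref{eq-rowcol} does not by itself bound $\|T\|_{(2)}$, since it allows a different coefficient in every column. One more encoding removes this freedom.

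\begin{proposition}\label{prop-three}
For all sequences $X$ and $H$ there are a $*$-homomorphism $\iota$ from $\cl D_\infty(X,H)$ into $\BB$ and a ucp map $E$ from $\BB$ into $\prod_kB(\ell^2(X_k)\otimes H_k)$ such that $E\circ\iota=\id$ and the range of $E$ lies in $\cl D_2(X,H)$.
\end{proposition}

\begin{proof}
We fix $k$ and drop it from the notation. Let $q=|X|^4+1$ and $\Theta=(\bb Z/q\bb Z)^X$. The functions
$$
f_{x,s}(\theta)=|\Theta|^{-1/2}e^{2\pi\mathrm is\theta_x/q}\qquad(x\in X,\ 1\leq s\leq q-1)
$$
are orthonormal in $\ell^2(\Theta)$. Thus $V(\delta_x\otimes e_s)=f_{x,s}$ is an encoding of $\ell^2(X)$ with $L=\bb C^{q-1}$. Tensor it with the identity of $H$, and denote the associated maps by $\iota'$ and $E'$. With the isometries of Lemma \ref{lem-square}, set
$$
\iota(T)=\sum_kU_k\,\iota'(T_k)\,U_k^*,\qquad E(y)=\big(E'(U_k^*yU_k)\big)_k.
$$
Then $E\circ\iota=\id$. By that lemma it suffices to prove two statements:
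\begin{enumerate}
\item[(a)] $\iota'(\cl D_\infty(X,H))\subset\cl D_\infty(\Theta,H)$;
\item[(b)] if $T$ satisfies \eqref{eq-rowcol}, then $\|E'(T)\|_{(2)}\leq4$.
\end{enumerate}

(a) Let $e$ be the projection onto the constants in $\ell^2(\bb Z/q\bb Z)$. For $c:X\to[0,1]$ the matrix $N_c=\bigotimes_{x\in X}\big(c_x1+(1-c_x)e\big)$ is doubly stochastic, and $N_cV=V(\operatorname{diag}(c)\otimes1)$. Similarly, $V$ intertwines a permutation of $X$ with the corresponding permutation of coordinates in $\Theta$. Every monomial contraction is a permutation matrix times a diagonal contraction. The latter is a combination of four matrices $\operatorname{diag}(c)$ with unimodular coefficients. Hence
$$
\iota'(T)=\widetilde T\,\iota'(1)\quad\mbox{for some }\widetilde T\mbox{ with }\|\widetilde T\|_{(\infty)}\leq5\|T\|_{(\infty)}.
$$
For a constant $r\in(0,1)$, the matrix $N_r$ multiplies by $r^j$ each character of $\Theta$ that involves exactly $j$ coordinates. Therefore $\|r^{-1}(N_r-N_0)-VV^*\|\leq r$. This is uniform in $k$, so $\iota'(1)\in\cl D_\infty(\Theta,H)$, and (a) follows.

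(b) Summing over $s$, we find
$$
E'(T)=\frac1{|\Theta|}\sum_{\theta',\theta}\kappa_{\theta',\theta}\otimes T(\theta',\theta),\qquad
\kappa_{\theta',\theta}(x',x)=\begin{cases}1&\mbox{if }\theta'_{x'}=\theta_x,\\-\frac1{q-1}&\mbox{otherwise.}\end{cases}
$$
Matrix units are monomial, so we always have $\|\kappa_{\theta',\theta}\otimes b\|_{(2)}\leq|X|^2\|b\|_2$. Suppose $\theta$ and $\theta'$ are both injective as functions on $X$. Then the entries equal to $1$ form a monomial matrix, and the bound improves to $(1+\frac{|X|^2}{q-1})\|b\|_2\leq2\|b\|_2$. The proportion of non-injective elements of $\Theta$ is at most $|X|^2/q$. Using both parts of \eqref{eq-rowcol}, we get
$$
\|E'(T)\|_{(2)}\leq2+2\cdot\frac{|X|^2}q\cdot|X|^2\leq4.
$$
This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Represent $\cl A$ faithfully and unitally on $\ell^2$. Choose projections $p_k$ of finite rank $m_k\geq2$ increasing to $1$. Define ucp maps
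$$
\phi_0:\cl A\to\prod_kM_{m_k},\quad\phi_0(a)=(p_kap_k)_k,\qquad\psi_0:\prod_kM_{m_k}\to\bb B,\quad\psi_0(T)=\lim_{\cl U}T_k.
$$
The limit is taken in the weak operator topology along a free ultrafilter $\cl U$. Then $\psi_0\circ\phi_0=\id$. Put $\cl A_0=C^*(\phi_0(\cl A))$. The sequence $\phi_0(a_1)\cdots\phi_0(a_n)$ converges strongly to $a_1\cdots a_n$, so $\psi_0(\cl A_0)\subset\cl A$. Moreover $\psi_0$ vanishes on null sequences, and $\psi_0((c_kT_k)_k)=(\lim_{\cl U}c_k)\psi_0(T)$ for $c\in\ell^\infty$. Thus $\psi_0(\widetilde{\cl A}_0)\subset\cl A$.

Apply Propositions \ref{prop-one}, \ref{prop-two} and \ref{prop-three} in turn, and number the resulting maps accordingly. We obtain
$$
\cl A\xrightarrow{\ \phi_0\ }\cl A_0\xrightarrow{\ \iota_1\ }\cl R(Z)\xrightarrow{\ \iota_2\ }\cl D_\infty(X,H)\xrightarrow{\ \iota_3\ }\BB
$$
and
$$
\BB\xrightarrow{\ E_3\ }\cl D_2(X,H)\xrightarrow{\ E_2\ }\cl R(Z)\xrightarrow{\ E_1\ }\widetilde{\cl A}_0\xrightarrow{\ \psi_0\ }\cl A.
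$$
The first composition $\phi$ is a completely positive contraction, and the second composition $\psi$ is ucp. Since $E_j\circ\iota_j=\id$ for each $j$, we have $\psi\circ\phi=\id$. As noted in the preliminaries, $\phi$ can be made unital.

If $\cl A$ is residually finite dimensional, take its representation to be a direct sum of finite dimensional ones, and choose the $p_k$ in its commutant. Then $\phi_0$ and the composition $\phi$ are injective $*$-homomorphisms, and $\phi\circ\psi$ is a conditional expectation onto $\phi(\cl A)$.
\end{proof}

\begin{question}
Is every separable C*-algebra $*$-isomorphic to the range of a conditional expectation on $\BB$?
\end{question}

\begin{proof}[Proof of Theorem \ref{thm-test}]
(1) Let $C^*_u(\cl S)$ be the universal C*-algebra of $\cl S$ \cite{KW}. It is separable, and each ucp map $\theta:\cl S\to\cl B$ extends to a unital $*$-homomorphism $\pi:C^*_u(\cl S)\to\cl B$. Take ucp maps $\phi$ and $\psi$ for $C^*_u(\cl S)$ from Theorem \ref{thm-main}. The map $\phi|_{\cl S}$ is a complete order embedding because $\phi$ has a ucp left inverse, and $\pi\circ\psi$ is the required extension of $\theta$.

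(2) Only sufficiency needs proof. Let $\cl B$ be a separable unital C*-algebra, with maps $\phi$ and $\psi$ from Theorem \ref{thm-main}. The composition
$$
\cl A\otimes_{\min}\cl B\xrightarrow{\id\otimes\phi}\cl A\otimes_{\min}(\BB)=\cl A\otimes_{\max}(\BB)\xrightarrow{\id\otimes\psi}\cl A\otimes_{\max}\cl B
$$
is contractive, and it is the identity on the algebraic tensor product. So $\cl A\otimes_{\min}\cl B=\cl A\otimes_{\max}\cl B$. By \cite{Kavruk}, this equality for $\cl B=C^*_u(\cl W_{3,2})$ implies that $\cl A$ is nuclear.
\end{proof}

\section{Quotient Weak Expectation Property}

We use the following results of Kirchberg \cite{Kirchberg}, for which see also \cite{OzawaQWEP} and \cite{PisierBook}.
\begin{itemize}
\item QWEP passes to quotients and to retracts.
\item Every separable subset of $\bb B$ lies in a separable unital C*-subalgebra with WEP.
\item $C^*(\bb F_\infty)$ is QWEP if and only if Connes' embedding problem has an affirmative answer.
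\end{itemize}
By \cite{MIP}, therefore, $C^*(\bb F_\infty)$ is not QWEP.

\begin{proof}[Proof of Theorem \ref{thm-QWEP}]
(1) By Theorem \ref{thm-main}, $C^*(\bb F_\infty)$ is a retract of $\BB$, so $\BB$ is not QWEP. Every C*-completion of $\bb B\otimes\bb B$ has $\BB$ as a quotient.

(2) Let $\phi$ and $\psi$ be the maps for $C^*(\bb F_\infty)$. The range of $\phi$ is separable, so it lies in the closed span of countably many elementary tensors. Choose a separable unital $\cl A\subset\bb B$ with WEP which contains all their factors. Restricting $\psi$, we see that $C^*(\bb F_\infty)$ is a retract of $\cl A\otimes_{\min}\cl A$.

(3) The tensor product of a QWEP algebra with a nuclear one is QWEP. Conversely, suppose $\cl M\otimes_{\min}\cl N$ is QWEP. Then so are its retracts $\cl M$ and $\cl N$. Assume that neither is nuclear. By Wassermann's theorem \cite{Wassermann}, each contains a C*-subalgebra isomorphic to $\prod_nM_n$.

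The formulas for $\phi_0$ and $\psi_0$ in the proof of Theorem \ref{thm-main} show that $\bb B$ is a retract of $\prod_nM_n$. Extending $\psi_0$ by Arveson's theorem, we see that $\bb B$ is a retract of both $\cl M$ and $\cl N$. Hence $\BB$ is a retract of $\cl M\otimes_{\min}\cl N$, contrary to (1).
\end{proof}

\begin{remark}
The last argument shows that every separable unital C*-algebra is a retract of $\cl M\otimes_{\min}\cl N$ whenever the von Neumann algebras $\cl M$ and $\cl N$ are not nuclear. Theorem \ref{thm-test} therefore holds for all these tensor products. This includes the minimal tensor square of the hyperfinite II$_1$ factor.
\end{remark}

\section{Appendix}

Here we prove Lemma \ref{lem-unitary}. Let $G=U(m)$, with its Haar probability measure and the operator norm metric. On $L^2(G)$ put $\lambda(u)f(g)=f(u^*g)$ and $\rho(h)f(g)=f(gh)$.

The irreducible representations of $G$ are indexed by integers $n_1\geq\dots\geq n_m$. The corresponding Casimir eigenvalue is
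$$
c(n)=\sum_in_i^2+\sum_{i<j}(n_i-n_j).
$$
For each $t>0$, the heat kernel is a continuous central probability density on $G$ which acts in this representation, and in its conjugate, as the scalar $e^{-tc(n)}$; see for instance \cite{Levy}.

\begin{proof}[Proof of Lemma \ref{lem-unitary}]
We first establish continuous versions of the four statements. By Schur orthogonality,
$$
V_0(\xi\otimes e_j)(g)=\sqrt m\,\langle g^*\xi,e_j\rangle
$$
defines an isometry into $L^2(G)$. It satisfies $\lambda(u)V_0=V_0(u\otimes1)$. Let $\nu$ be the heat kernel measure for which $e^{-tm}=1/2$, and put
$$
T_0=2\int_{\bb T}\int_G\zeta\,\rho(\zeta h)\,d\nu(h)\,d\zeta.
$$
This operator is compact. On the complex conjugates of the coefficients of the representation indexed by $n$, it acts as $2^{1-c(n)/m}$ if $\sum_in_i=1$, and as $0$ otherwise.

The range of $V_0$ corresponds to $n=(1,0,\dots,0)$, for which $c(n)=m$. Any other $n$ with $\sum_in_i=1$ has $n_1\geq1$ and $n_m\leq-1$, so
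$$
c(n)\geq2+(m-1)(n_1-n_m)\geq2m.
$$
By the Peter--Weyl theorem,
\begin{equation}\label{eq-heat}
\|T_0^r-V_0V_0^*\|\leq2^{-r}\qquad(r=1,2,\dots).
\end{equation}

Next, conjugation by $G$ is irreducible on the matrices of trace zero. For $h\in G$ and unit vectors $\xi,\eta$, Schur orthogonality gives
$$
\int_G|\langle g(h-\tr(h)1)g^*\xi,\eta\rangle|^2\,dg\leq\frac m{m^2-1}.
$$
Hence, for measurable $f$ with $|f|\leq1$,
\begin{equation}\label{eq-mix}
\Big\|\int_Gf(g)\,g(h-\tr(h)1)g^*\,dg\Big\|\leq2/\sqrt m.
\end{equation}

We now discretize. Given $\epsilon>0$, let $S$ be a finite Borel partition of $G$ into sets of equal measure and diameter less than $\epsilon$. To find one, start from a partition into sets of positive measure and diameter less than $\epsilon/4$. Since $G$ is connected, moving small pieces between sets whose closures meet makes all the measures rational, and we can then subdivide.

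Choose $g_s\in s$ for each $s\in S$. Regard $L^2(S)$ as the subspace of step functions in $L^2(G)$, and let $Q$ be the projection onto it. As $\epsilon\to0$, we have $Q\to1$ strongly and $\|W-V_0\|\to0$. For small $\epsilon$, the isometry $V=W(W^*W)^{-1/2}$ therefore satisfies (1). Statement (4) follows from \eqref{eq-mix}, with an error of at most $2\epsilon$.

The matrices $Q\lambda(u)Q$ and $Q\rho(h)Q$ are doubly stochastic. By Birkhoff's theorem they are convex combinations of matrices $C_\sigma$ and $C_\theta$ respectively, where the set $\sigma s$ meets $u^*s$, and the set $\theta s$ meets $sh$, for every $s$. Such permutations satisfy
$$
\|g_{\sigma s}-u^*g_s\|\leq2\epsilon,\qquad\|g_{\theta s}-g_sh\|\leq2\epsilon.
$$
The first inequality implies that $\|C_\sigma W-W(u\otimes1)\|\to0$ as $\epsilon\to0$, uniformly in $u$. This gives (2).

Finally, $QT_0Q$ lies in the closed convex hull of the operators $2\zeta C_\theta$, where $|\zeta|=1$ and $\theta$ is as above for some $h\in G$. So it is within $\epsilon$ of an average $T=\frac2D\sum_{t=1}^D\zeta_tC_{\theta_t}$. By repeating terms we may assume that $D$ is a perfect square. Extend $T$ by zero to $L^2(G)$. Since $T_0$ is compact, $\|T-T_0\|\to0$ as $\epsilon\to0$. Also $\|VV^*-V_0V_0^*\|\to0$. Only finitely many powers occur in (3), so (3) follows from \eqref{eq-heat} once $\epsilon$ is small enough.
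\end{proof}

\end{document}
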